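\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\tm}{\mathrm{time}}
\allowdisplaybreaks

\begin{document}

\title{Distance-Constrained Vehicle Routing\\ with Doubly Logarithmic Guarantees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Electric vehicles that charge only at a depot must serve their clients on a single battery. Minimizing the size of such a fleet is the distance-constrained vehicle routing problem. We consider two questions about it. Can the approximation ratio $O(\log D/\log\log D)$ for range $D$, due to Friggstad and Swamy (2014), be improved? And how tight is the standard linear program over routes? We address both by restricting the spare charge of a vehicle to a short list of levels and studying flows in a network with one copy per level. We obtain a polynomial-time $O((\log\log D)^2)$-approximation in general metrics, an exponential improvement. We also construct instances with $n$ clients whose integrality gap is $\Omega(\log\log D/\log\log\log D)$ and $\Omega(\log n/\log\log n)$. The worst-case gap is therefore $(\log\log D)^{\Theta(1)}$ in terms of the range and $(\log n)^{1-o(1)}$ in terms of the number of clients.
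\end{abstract}

\section{Introduction}

A vehicle that cannot recharge on the road has a hard limit on the length of its route. The limit matters most for remote clients. A vehicle bound for such a client can afford almost no detour, while one that stays near the depot can afford a large one. An operator must plan for all of these routes together, and so faces two questions. First, how close to the smallest possible fleet can an efficient algorithm get? Second, how far can the fractional fleet size, the lower bound used in column generation, be from the true one?

We study these questions in the \emph{distance-constrained vehicle routing problem} (DVRP) \cite{LDN84,LSD92}. We are given a metric with integer distances, a depot, $n$ clients and a range $D$. The goal is to visit all clients with the fewest routes that start at the depot and have length at most $D$. We write $\OPT$ for this number and $\LP$ for its fractional counterpart. Nagarajan and Ravi \cite{NR12} gave an $O(\log\min\{D,n\})$-approximation. Friggstad and Swamy \cite{FS14} improved the dependence on the range to $O(\log D/\log\log D)$ and showed that the integrality gap $\OPT/\LP$ is also $O(\LP)$. They left open whether the structure of routes allows better guarantees. To our knowledge, these remain the best published bounds in general metrics.

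Our approach resembles the work of Pulyassary, Kollias, Schild, Shmoys and Wu on electric vehicle flows \cite{PKSSW23}. They show that only a short list of battery levels is needed, each tied to a threshold at some station. A fleet then becomes a flow in an augmented network with one copy of each node per level. We describe a similar network for the DVRP, which they do not consider. Here the levels are tied to the largest charge with which each client can be reached, and $J\le 2+\log_2 D$ of them suffice. The new difficulty is that the flow must be rounded. A single copy can be rounded at constant loss \cite{FS14}, but a client may collect small amounts of coverage from many copies.

We show that the cost of this interaction is polylogarithmic in the number of levels. Theorem~\ref{thm:upper} rounds any flow at a loss of $O(\log^2 J)$, by letting consecutive copies pool their routes. Theorem~\ref{thm:lower} shows that a loss of $\Omega(\log J/\log\log J)$ can be unavoidable. Table~\ref{tab:results} gives the resulting bounds. They answer the question of \cite{FS14} for this relaxation. Exponentially better guarantees exist in terms of $D$ and of $\LP$. In terms of $n$, the generic set cover bound cannot be improved by more than a factor $O(\log\log n)$.

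\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{l|c|c|c}
Parameter & Previous guarantee & New guarantee & New lower bound on gap\\\hline
Range $D$ & $O\big(\frac{\log D}{\log\log D}\big)$ \cite{FS14} & $O((\log\log D)^2)$ & $\Omega\big(\frac{\log\log D}{\log\log\log D}\big)$\\
Value $\LP$ & $O(\LP)$ \cite{FS14} & $O(\log^2\LP)$ & $\Omega\big(\frac{\log\LP}{\log\log\LP}\big)$\\
Clients $n$ & $O(\log n)$ \cite{NR12} & unchanged & $\Omega\big(\frac{\log n}{\log\log n}\big)$
\end{tabular}
\caption{Guarantees are polynomial-time approximation ratios relative to $\LP$.}
\label{tab:results}
\end{table}

Two limitations should be stated. In the first two rows, the exponent of the logarithm lies between one and two, and we do not determine it. Also, the lower bounds concern the relaxation; we make no claim about computational hardness.

Our results add to a long line of work on routing with limited range. On trees, the DVRP has constant-factor approximations \cite{NR12,DMZ23}. The case of one level is regret-bounded vehicle routing, where the constant of \cite{FS14} has recently been improved, both in symmetric \cite{ZX26} and in asymmetric metrics \cite{CT26}. The tour version of the gas station problem \cite{KMM11} has a guarantee that degrades as clients move away from the stations; for uniform prices, Corollary~\ref{cor:variants} removes this dependence. We borrow several tools. Grouping clients by powers of two is from \cite{NR12}. Splitting a route by regret, and the rounding of a single level, are from \cite{FS14}. Our pools are the intervals of a binary indexed tree \cite{Fen94}, and dyadic intervals are used in a related way in inventory routing \cite{NS16,BO20}. The lower bound is in the spirit of recursive constructions for priority network design \cite{CGNS08} and of the geometric budgets in non-uniform $k$-center \cite{CGK16}. Its last step is the covering argument behind the Hardy--Littlewood maximal inequality.

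\section{The Range-Constrained Routing Model}\label{sec:model}

Let $V$ be a set of $n\geq 1$ clients and $r$ a depot. Let $d$ be a metric on $V\cup\{r\}$ with positive integer distances between distinct points. Each vehicle leaves $r$ with $D\in\mathbb N$ units of charge and uses one unit per unit of distance. We assume that $d(r,v)\le D$ for all $v\in V$. The largest charge with which a vehicle can reach $v$ is
\[
\sigma_v:=D-d(r,v).
\]

A \emph{route} is a sequence $P=r\,v_1\cdots v_p$ in which $v_1,\dots,v_p$ are distinct clients. Let $d_P(v)$ be the length of $P$ from $r$ to $v$, and let $d(P)=d_P(v_p)$. The route is \emph{feasible} if $d(P)\le D$, and $\mathcal P$ is the set of feasible routes. Following \cite{FS14}, the \emph{regret} of $P$ at $v$ is
\[
\reg_P(v):=d_P(v)-d(r,v),\qquad\text{and}\qquad \reg(P):=\reg_P(v_p).
\]
A vehicle on $P$ thus reaches $v$ with charge $\sigma_v-\reg_P(v)$. By the triangle inequality, regret is nonnegative and nondecreasing along a route. For the same reason, deleting clients from $P$ does not increase $\reg(P)$. Finally,
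\begin{equation}\label{eq:feasible}
P\text{ is feasible}\iff \reg(P)\le\sigma_{v_p}.
\end{equation}

We study the following two problems.\\
(i) \emph{Minimum fleet problem (DVRP)}: find a smallest set of feasible routes that visits every client. Its size is $\OPT$.\\
(ii) \emph{Fractional fleet problem}: compute
\begin{equation}\tag{$\mathrm{P_{fleet}}$}\label{P:fleet}
\LP:=\min\Big\{\sum_{P\in\mathcal P}x_P \;:\; \sum_{P\in\mathcal P:\,v\in P}x_P\ge1\quad\forall v\in V,\qquad x\ge0\Big\}.
\end{equation}

We call the sum of the weights on the routes through $v$ the \emph{coverage} of $v$. We write $[m]=\{1,\dots,m\}$, and logarithms inside $O(\cdot)$ are taken to be at least one. The algorithm uses two published results.

\begin{fact}[{\cite[Section 3]{FS14}}]\label{fact:round}
There is an absolute constant $C$ with the following property. Let $R\ge0$ and $\emptyset\ne V'\subseteq V$. Suppose we are given routes on $V'$ of regret at most $R$, with nonnegative weights of sum $k$, such that every client of $V'$ has coverage at least $1$. Then we can find in polynomial time at most $Ck$ routes on $V'$, each of regret at most $R$, that visit all of $V'$.\footnote{The result is stated for $R>0$. Regrets are integers, so $R=0$ is the same as $R=1/2$.}
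\end{fact}

\begin{fact}[\cite{FS14,BCKLMM07,CKP12}]\label{fact:solve}
A feasible solution of \eqref{P:fleet} with polynomial support and value $O(\LP)$ can be computed in polynomial time.
\end{fact}

Fact~\ref{fact:solve} is obtained by running the ellipsoid method on the dual, with a constant-factor algorithm for orienteering as an approximate separation oracle.

\section{Approximating the minimum fleet}\label{sec:upper}

The \emph{level} $\lambda_v$ of a client $v$ is the largest number in $\{0,1,2,4,8,\dots\}$ that is at most $\sigma_v$. Let $b_1<\dots<b_J$ be the levels that occur, so that $J\le\min\{n,\,2+\log_2D\}$.

The \emph{level-augmented network} has one copy for each $j\in[J]$. Copy $j$ contains the depot and the clients $v$ with $\lambda_v\ge b_j$. A \emph{route of copy $j$} visits only these clients and has regret at most $b_j$. One can think of the vehicle as setting aside $b_j$ units of charge for detours. A lower copy contains more clients, and a higher copy permits longer detours. By \eqref{eq:feasible}, every route of every copy is feasible.

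Our first lemma shows that these routes are enough. It plays the role of the battery-level lemma of \cite{PKSSW23}, and its proof combines arguments from \cite{NR12,FS14}.

\begin{lemma}\label{lem:levels}
Let $P$ be a feasible route, and let $b_j$ be the smallest level of a client on $P$. Then the clients of $P$ can be divided among at most four routes of copy $j$.
\end{lemma}

\begin{example}
Let $D=20$. Take clients $u,v,w$ at distances $11,15,19$ from the depot, with $d(u,v)=5$, $d(v,w)=4$ and $d(u,w)=9$. Then $(\sigma_u,\sigma_v,\sigma_w)=(9,5,1)$. The copies have levels $1$, $4$ and $8$, and they contain $\{u,v,w\}$, $\{u,v\}$ and $\{u\}$. The route $r\,u\,v\,w$ has regret $1$, so it belongs to the lowest copy. The route $r\,v\,u$ is feasible but has regret $9$, so it belongs to no copy. Lemma~\ref{lem:levels} replaces it by $r\,v$ and $r\,u$ in the copy of level $4$.
\end{example}

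Let $x$ be a feasible solution of \eqref{P:fleet} of value $\kappa$. We split each route by Lemma~\ref{lem:levels} and give each piece the weight of that route. This yields a \emph{flow} $y$ in the augmented network, that is, a weighting of the routes of its copies.\footnote{The same sequence of clients in two different copies counts as two routes.} Its total weight is $k\le4\kappa$, and every client has coverage at least $1$. The next lemma shortens the list of levels further when $k$ is small.

\begin{lemma}\label{lem:ranks}
From $y$ we can compute levels $\beta_1<\dots<\beta_m$ with $1\le m\le\min\{J,2k\}$, a rank $s(v)\in[m]$ for every client, and a rank $s(P)\in[m]$ for some of the routes, such that:
\begin{itemize}
\item[(a)] $\sigma_v\ge\beta_{s(v)}$ for every client, and $\reg(P)\le\beta_{s(P)}$ for every ranked route;
\item[(b)] every client $v$ has coverage at least $1/2$ from the routes of rank at most $s(v)$.
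\end{itemize}
\end{lemma}

Suppose that we pool the routes of several ranks and round them together by Fact~\ref{fact:round}. The output inherits the regret bound of the highest rank $\mu$ in the pool, so it can safely serve any client with $s(v)\ge\mu$. There are two sources of loss. The coverage of a client is divided among several pools, and a route is paid for once in each pool that contains it. Pools of one rank can lose a factor $m$ in the first way, and pools that are prefixes of $[m]$ can lose a factor $m$ in the second. Dyadic pools make both losses logarithmic.

For $\mu\in[m]$, let $\nu(\mu)$ be the largest power of two that divides $\mu$, and define
\[
I_\mu:=\{\mu-\nu(\mu)+1,\dots,\mu\},\qquad h:=1+\lfloor\log_2m\rfloor .
\]
Every prefix $[s]$ is a union of at most $h$ pools $I_\mu$ with $\mu\le s$, and every rank lies in at most $h$ pools. We assign each client to a pool that gives it coverage at least $1/(2h)$, and we round each pool separately. Algorithm~\ref{alg:main} in Appendix~\ref{app:upper} lists the steps.

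\begin{theorem}\label{thm:upper}
Given a feasible solution of \eqref{P:fleet} of value $\kappa$, Algorithm~\ref{alg:main} computes in polynomial time at most
\[
8C\,\big(1+\log_2\min\{J,8\kappa\}\big)^2\,\kappa
\]
feasible routes that visit every client. Consequently, the DVRP has a polynomial-time algorithm that uses at most $O\big(\min\{(\log\log D)^2,\ \log^2\LP\}\big)\cdot\LP$ routes.
\end{theorem}

For polynomially bounded distances, the ratio drops from $O(\log n/\log\log n)$ to $O((\log\log n)^2)$. The theorem also applies to three related problems. The last of them is the \emph{uniform-price tour gas station problem} \cite{KMM11}. Given stations, clients and a tank of size $U$, it asks for a shortest closed walk from a given station that visits all clients and travels at most $U$ between consecutive visits to stations.

\begin{corollary}\label{cor:variants}
In metrics with integer distances, the following can be computed in polynomial time.
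\begin{itemize}
\item[(a)] An $O((\log\log U)^2)$-approximation for the fewest closed tours through $r$, each of length at most $U$, that visit all clients.
\item[(b)] For any $\varepsilon\in(0,1]$, a set of $O((\log\log(1/\varepsilon))^2)\cdot\OPT$ routes of length at most $(1+\varepsilon)D$ that visit all clients.
\item[(c)] An $O((\log\log U)^2)$-approximation for every feasible instance of the uniform-price tour gas station problem.
\end{itemize}
\end{corollary}

Part (b) improves the factor $O(\log(1/\varepsilon))$ of \cite{NR12}. For part (c), the algorithm of \cite{KMM11} has ratio $\frac32\cdot\frac{1+\alpha}{1-\alpha}$ when every client lies within $\alpha U/2$ of a station. That ratio is unbounded as $\alpha\to1$.

\section{Integrality Gap of the Fractional Fleet Problem}\label{sec:lower}

To bound the gap from below, we first design the augmented network and then find a metric that produces it. In Sec.~\ref{subsec:chains}, we build a system with $T$ kinds of chains. Each kind can cover the whole system, but half of every kind together cannot. In Sec.~\ref{subsec:metric}, we place many such systems at different levels, so that the same vehicle follows a different kind of chain in different systems.

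\subsection{Nested chain systems}\label{subsec:chains}

A \emph{chain system} of depth $T$, length $H$ and width $w$ is a set $Z$ of $Hw$ elements together with transitive relations
\[
{\prec_1}\ \supseteq\ {\prec_2}\ \supseteq\ \cdots\ \supseteq\ {\prec_T}.
\]
Each element has a time in $[H]$, and there are $w$ elements at each time. We require that $z\prec_1z'$ implies $\tm(z)<\tm(z')$. A \emph{$t$-chain} is a set in which any two distinct elements are related by $\prec_t$. Chains with a small index are the most flexible, and they will belong to vehicles that can afford large detours.

\begin{lemma}\label{lem:chains}
Let $T$ be a power of two and let $\delta=2^{1-2T}$. There are integers $H\le T^{8T}$ and $a_1,\dots,a_T$, with $a_1=1$, $a_{t+1}\ge2a_t$ and $a_T\le H$, such that for every $w\ge1$ some chain system of depth $T$, length $H$ and width $w$ has the following properties.
\begin{itemize}
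\item[(C1)] For each $t$, the set $Z$ can be partitioned into $a_tw$ many $t$-chains.
\item[(C2)] Any family that consists of at most $a_tw/2$ many $t$-chains for each $t\in[T]$ leaves at least $\delta Hw$ elements uncovered.
\end{itemize}
\end{lemma}

By (C1), a weight of $1/T$ on each chain of each partition covers $Z$ fractionally. By (C2), $T/2$ times this budget does not suffice integrally. The proof doubles the depth in each step, by crossing two systems at random. Doubling is what keeps $\log H$ within $O(T\log T)$.

\subsection{From chain systems to metrics}\label{subsec:metric}

Fix a system from Lemma~\ref{lem:chains} of width $w=1$, and identify $Z$ with $[H]$ through time. Set
\[
L:=a_T,\qquad W:=4HL,\qquad D:=W^{2L+1}.
\]
For each integer $j$ with $L<j\le2L$, \emph{stage} $j$ consists of the clients $(j,z)$ with $z\in[H]$. The depot alone forms stage $2L+1$. Define
\[
\sigma(j,z):=(H+1-z)\,W^j,\qquad \sigma(r):=D .
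\]
The values of $\sigma$ in stage $j$ lie in $[W^j,HW^j]$, and all values are distinct. We build an undirected graph with two types of edges.
\begin{itemize}
\item[--] \emph{Type I edges} join any two nodes $u,v$ in different stages. They have length $|\sigma(u)-\sigma(v)|$.
\item[--] \emph{Type II edges} join $(j,z)$ and $(j,z')$ whenever $z\prec_1z'$. They have length
\[
\sigma(j,z)-\sigma(j,z')+W^{\,j-a_t},
\]
where $t$ is the largest index with $z\prec_tz'$.
\end{itemize}
Let $d$ be the shortest-path metric of this graph. All lengths are positive integers, because $j>L\ge a_t$. No edge is shorter than the difference in $\sigma$ between its ends, and $r$ is joined to every client by a type I edge. Hence $d(r,v)=D-\sigma(v)$, which means that $\sigma(v)=\sigma_v$.

For $1\le g\le L$, let $t(g)$ be the least index $t$ with $g\le a_t$. The next lemma shows that the lowest stage a vehicle reaches limits what it can do in the other stages.

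\begin{lemma}\label{lem:walks}
Let $Q$ be a walk in the graph that starts at $r$ and has length at most $D$. Let $i$ be the lowest stage that it visits. For every $j$ with $i<j\le2L$, the set $\{z: Q\text{ visits }(j,z)\}$ is a $t(j-i)$-chain.
\end{lemma}

A fractional solution spreads its vehicles evenly over about $2L$ levels, with weight $2/T$ on each. Every stage then has enough weight of every kind. An integral solution may concentrate its vehicles on a few levels. However, if it has at most $L/4$ vehicles, then some stage sees a low density of vehicles in every window below it. By (C2), that stage is not covered.

\begin{theorem}\label{thm:lower}
For every power of two $T$, the instance above has
\[
n\le T^{16T},\qquad \log_2D\le6\,T^{16T},\qquad \OPT>\frac T{16}\,\LP .
\]
Consequently, for large $X$ there is an instance in which $n$, $J$, $\LP$ and $\log_2D$ are all at most $X$ and the integrality gap is $\Omega(\log X/\log\log X)$.
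\end{theorem}

The gap of any set cover relaxation with $n$ elements is at most $1+\ln n$ \cite{Lov75}. Theorem~\ref{thm:lower} thus determines the gap of \eqref{P:fleet} in terms of $n$ up to a factor $O(\log\log n)$. With Theorem~\ref{thm:upper}, it also shows that the worst gap for range at most $D$ lies between $(\log\log D)^{1-o(1)}$ and $O((\log\log D)^2)$.

\appendix

\section{Proofs from Section \ref{sec:upper}}\label{app:upper}

\noindent\emph{Proof of Lemma \ref{lem:levels}.}
Let $v$ be a client on $P$ with $\lambda_v=b_j$, let $v_p$ be the last client of $P$, and let $\ell=d(P)-d_P(v)$. The triangle inequality gives $d(r,v_p)\ge d(r,v)-\ell$. Therefore
\[
\reg(P)\le\reg_P(v)+2\ell\le2\big(\reg_P(v)+\ell\big)=2\big(d(P)-d(r,v)\big)\le2\sigma_v .
\]
All clients of $P$ belong to copy $j$. If $b_j=0$, then $\sigma_v=0$ and $P$ itself is a route of copy $j$.

Otherwise $\sigma_v<2b_j$, so $\reg(P)<4b_j$. Group the clients $u$ of $P$ by the value $\lfloor\reg_P(u)/b_j\rfloor\in\{0,1,2,3\}$. Regret is nondecreasing, so each nonempty group is a consecutive part $u\cdots u'$ of $P$. The route $r\,u\cdots u'$ has regret
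\[
d(r,u)+d_P(u')-d_P(u)-d(r,u')=\reg_P(u')-\reg_P(u)<b_j ,
\]
so it is a route of copy $j$. \hfill$\square$

\bigskip
\noindent\emph{Proof of Lemma \ref{lem:ranks}.}
Let $k_j$ be the weight of $y$ in copy $j$, and put $j_0=0$. Given $j_{s-1}$, let $j_s$ be the least index with
\[
\sum_{j_{s-1}<j\le j_s}k_j>\tfrac12 ,
\]
and stop when there is no such index. This gives $j_1<\dots<j_m$ with $m\le\min\{J,2k\}$. Put $\beta_s=b_{j_s}$. A route of copy $j\le j_m$ receives the least rank $s$ with $j\le j_s$. Its regret is at most $b_j\le\beta_s$.

Now let $v$ be a client with $\lambda_v=b_{j(v)}$. Only the copies $1,\dots,j(v)$ contain $v$, so their total weight is at least $1$. Hence $j_1$ exists and $j_1\le j(v)$. Let $s(v)$ be the largest $s$ with $j_s\le j(v)$. Then $\beta_{s(v)}\le\lambda_v\le\sigma_v$, which completes (a).

The copies $j$ with $j_{s(v)}<j\le j(v)$ have total weight at most $1/2$. Otherwise $j_{s(v)+1}$ would exist and be at most $j(v)$. So the copies $j\le j_{s(v)}$ give $v$ coverage at least $1/2$. Their routes are exactly those of rank at most $s(v)$, which proves (b). \hfill$\square$

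\begin{algorithm}[ht]
\caption{Rounding a fractional fleet.}\label{alg:main}
Split the routes of $x$ by Lemma~\ref{lem:levels} to obtain the flow $y$.\\
Compute $\beta_1,\dots,\beta_m$ and the ranks by Lemma~\ref{lem:ranks}. Set $h=1+\lfloor\log_2m\rfloor$.\\
Assign each client $v$ to an index $\mu\le s(v)$ such that the routes with rank in $I_\mu$ give $v$ coverage at least $1/(2h)$. Let $V_\mu$ be the set of clients assigned to $\mu$.\\
For each $\mu$ with $V_\mu\neq\emptyset$, take the routes with rank in $I_\mu$, delete the clients outside $V_\mu$, multiply the weights by $2h$, and apply Fact~\ref{fact:round} with $V'=V_\mu$ and $R=\beta_\mu$.\\
\Return{all routes found in step 4.}
\end{algorithm}

\bigskip
\noindent\emph{Proof of Theorem \ref{thm:upper}.}
We first verify the two properties of the pools. The prefix $[s]$ is the union of $I_s$ and $[s-\nu(s)]$, and $s-\nu(s)$ has one binary digit $1$ fewer than $s$. Since $s\le m$ has at most $h$ binary digits, $[s]$ is a union of at most $h$ pools $I_\mu$ with $\mu\le s$. Next, two distinct pools with the same value of $\nu$ are disjoint, and $\nu$ takes at most $h$ values on $[m]$. So every rank lies in at most $h$ pools.

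By the first property and Lemma~\ref{lem:ranks}(b), step 3 can be carried out for every client. In step 4, each route has rank at most $\mu$, so its regret is at most $\beta_\mu$. Deleting clients preserves this bound, and routes that become empty are dropped. After scaling, each client of $V_\mu$ has coverage at least $1$. Hence Fact~\ref{fact:round} applies.

The routes that it returns have regret at most $\beta_\mu$ and visit only clients of $V_\mu$. Each such client satisfies $\sigma_v\ge\beta_{s(v)}\ge\beta_\mu$, so the routes are feasible by \eqref{eq:feasible}. The sets $V_\mu$ partition $V$, so every client is visited.

Let $y(I_\mu)$ be the weight of the routes with rank in $I_\mu$. By the second property, the number of routes returned is at most
\[
\sum_{\mu=1}^m C\cdot2h\cdot y(I_\mu)\le2Ch^2k\le8Ch^2\kappa .
\]
The stated bound follows from $m\le\min\{J,2k\}\le\min\{J,8\kappa\}$. There are at most $m\le n$ calls to Fact~\ref{fact:round}, so the running time is polynomial. For the last statement, take $x$ from Fact~\ref{fact:solve} and use $J\le2+\log_2D$. \hfill$\square$

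\bigskip
\noindent\emph{Proof of Corollary \ref{cor:variants}.}
In (a) and (c) we double all distances and $U$, so that $D=U/2$ is an integer.

(a) A feasible route, driven out and back, is a closed tour of length at most $U$. Conversely, cutting a closed tour at its midpoint and reversing the second half gives at most two feasible routes. So Theorem~\ref{thm:upper} applies with a further loss of two.

(b) Apply Theorem~\ref{thm:upper} with range $D+\lfloor\varepsilon D\rfloor$, which does not increase the optimum. If $\varepsilon D<1$, then $J\le2+\log_2(1/\varepsilon)$. Otherwise every $\sigma_v$ in the new instance lies in $[\varepsilon D/2,\,2D]$, so $J\le2+\log_2(4/\varepsilon)$.

(c) Let $S$ be the set of stations and $\ell^*$ the optimal length. By feasibility, $d(v,S)\le U/2$ for every client. Call $v$ \emph{far} if $d(v,S)>U/4$. Form a DVRP instance on the far clients by contracting $S$ to a depot:
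\[
d'(r,v)=d(v,S),\qquad d'(u,v)=\min\{d(u,v),\ d(u,S)+d(v,S)\}.
\]
Consider a part of the optimal walk between consecutive stations that contains a far client. Its length lies in $(U/2,U]$, and its two halves give at most two feasible routes. So the DVRP optimum is at most $4\ell^*/U$, and Theorem~\ref{thm:upper} finds $q=O((\log\log U)^2)\cdot\ell^*/U$ routes.

No feasible route uses the second term of the minimum, since that term exceeds $U/2$. Each route is therefore a path of length at most $U/2$ from some station in the original metric. This station is within $U/2$ of a client, and the client is within $U/2$ of a station on the optimal walk. Adding $q$ detours of length at most $2U$ to the optimal walk gives a feasible walk of length at most $\ell^*+2qU$. It visits the $q$ starting stations, the given initial station and all clients that are not far.

All of these points are within $U/4$ of a station. The algorithm of \cite{KMM11} with $\alpha=1/2$ thus finds a feasible walk through them of length at most $\frac92(\ell^*+2qU)$. Inserting the $q$ routes as round trips adds at most $qU$ and visits all far clients. \hfill$\square$

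\section{Proofs from Section \ref{sec:lower}}\label{app:lower}

\noindent\emph{Proof of Lemma \ref{lem:chains}.}
We use induction on $T$. For $T=1$, take $H=1$, $a_1=1$ and the empty relation. A chain then has at most one element, so (C1) and (C2) hold with $\delta=1/2$.

Suppose that the lemma holds for $T$, with parameters $H$, $\delta$ and $a_1,\dots,a_T$. Fix $w\ge1$, and put
\[
\delta':=\delta^2/2=2^{1-4T},\qquad B:=(1/\delta')^2=2^{8T-2},\qquad N:=HBw .
\]
Let $Z^-$ be a system of width $w$ and $Z^+$ a system of width $N$, both given by the induction hypothesis. Let $Z^+_\tau$ be the set of the $N$ elements of $Z^+$ at time $\tau$.

\smallskip
\emph{Elements.} The new system consists of the tuples
\[
e=(\tau,p,z,q)\in[H]\times[B]\times Z^-\times[B].
\]
Its times are the tuples $(\tau,p,\tm(z),q)$ in lexicographic order. It therefore has width $w$ and length
\[
H'=(HB)^2\le T^{16T}\,2^{16T}=(2T)^{16T}.
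\]
The elements with a given pair $(\tau,p)$ form a \emph{cell}, which has size $N$. Cells are ordered by time. For each cell $(\tau,p)$ we will choose a bijection from the cell to $Z^+_\tau$. We write $\pi(e)\in Z^+$ for the image of $e$.

\smallskip
\emph{Relations.} Let $e=(\tau,p,z,q)$ and $e'=(\tau',p',z',q')$, and let $t\in[T]$.
\begin{itemize}
\item[--] We set $e\prec'_te'$ if the cell of $e$ is earlier than the cell of $e'$. If they lie in the same cell, we set $e\prec'_te'$ when $z\prec_tz'$, or when $z=z'$ and $q<q'$.
\item[--] We set $e\prec'_{T+t}e'$ if $\pi(e)\prec_t\pi(e')$, or if $\pi(e)=\pi(e')$ and $p<p'$.
\end{itemize}
These relations are lexicographic combinations of strict partial orders. They are therefore transitive, and they respect time. Each of the two families is nested. If $e\prec'_{T+1}e'$, then $e$ lies in an earlier cell than $e'$, so $e\prec'_Te'$. Hence all $2T$ relations are nested.

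Put $a'_t=a_t$ and $a'_{T+t}=HB\,a_t$ for $t\in[T]$. Then $a'_{T+1}=HB\ge2a_T$ and $a'_{2T}\le H^2B\le H'$, so these numbers meet the requirements. Neither they nor $H'$ depend on $w$.

\smallskip
\emph{Property (C1).} If $K$ is a $t$-chain of $Z^-$, then the elements with $z\in K$ form a $t$-chain. A partition of $Z^-$ thus gives a partition into $a'_tw$ many $t$-chains. If $K$ is a $t$-chain of $Z^+$, then $\pi^{-1}(K)$ is a $(T+t)$-chain. A partition of $Z^+$ thus gives a partition into $a_tN=a'_{T+t}w$ many $(T+t)$-chains.

\smallskip
\emph{Choice of the bijections.} Fix $\tau$. For sets $Y\subseteq Z^+_\tau$ and $X_1,\dots,X_B\subseteq Z^-$, let $\xi$ be the number of elements $e=(\tau,p,z,q)$ with $z\in X_p$ and $\pi(e)\in Y$. We claim that the $B$ bijections for this $\tau$ can be chosen so that, for all such sets,
\begin{equation}\label{eq:mixing}
\xi\ \ge\ \sum_{p=1}^B\frac{|X_p|}{Hw}\,|Y|\;-\;\delta'BN .
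\end{equation}
Choose the bijections independently and uniformly at random, and fix the sets. The contribution of cell $p$ to $\xi$ is the number of members of $Y$ in a sample of size $B|X_p|\le N$ drawn from $Z^+_\tau$ without replacement. Its mean is $B|X_p||Y|/N=|X_p||Y|/(Hw)$. By Hoeffding's bounds \cite{Hoe63}, which also hold without replacement, the centered contribution has moment generating function at most $\exp(\theta^2N/8)$ for all real $\theta$. The $B$ contributions are independent. So \eqref{eq:mixing} fails with probability at most
\[
\exp\big(-2(\delta'BN)^2/(BN)\big)=\exp(-2N).
\]
There are $2^N\cdot2^{BHw}=4^N$ choices of the sets, and $4^N\exp(-2N)<1$. This proves the claim. We fix such bijections for every $\tau$.

\smallskip
\emph{Property (C2).} Consider a family with at most $a'_tw/2$ many $t$-chains for each $t\in[2T]$.

For $t\le T$, the part of a $t$-chain inside one cell projects, by $e\mapsto z$, to a $t$-chain of $Z^-$. Let $X_{\tau,p}$ be the set of elements of $Z^-$ that lie in none of these projections for the cell $(\tau,p)$. By (C2) for $Z^-$, we have $|X_{\tau,p}|\ge\delta Hw$.

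A $(T+t)$-chain is mapped by $\pi$ to a $t$-chain of $Z^+$, and there are at most $a_tN/2$ of these for each $t$. Let $Y_\tau$ be the set of elements of $Z_\tau^+$ that lie in none of these images. By (C2) for $Z^+$, we have $\sum_\tau|Y_\tau|\ge\delta HN$.

An element $e=(\tau,p,z,q)$ with $z\in X_{\tau,p}$ and $\pi(e)\in Y_\tau$ is uncovered. By \eqref{eq:mixing}, the number of these elements is at least
\[
\sum_{\tau=1}^H\big(\delta B|Y_\tau|-\delta'BN\big)\ \ge\ (\delta^2-\delta')\,HBN\ =\ \delta'H'w .
\]
This completes the induction. \hfill$\square$

\bigskip
\noindent\emph{Proof of Lemma \ref{lem:walks}.}
We use the following observation.
\begin{equation}\label{eq:jump}
\text{An edge with an end in stage $j'$ changes $\sigma$ by at least $W^{j'}/2$.}
\end{equation}
Indeed, the change is at least $W^{j'}$ inside the stage. It is at least $W^{j'}-HW^{j'-1}$ towards a lower stage, and at least $W^{j'+1}-HW^{j'}$ towards a higher one. Since $W\ge4H$, both of these are at least $W^{j'}/2$.

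The \emph{loss} of a step from $u$ to $u'$ is its length minus $\sigma(u)-\sigma(u')$. Losses are nonnegative, and a step that increases $\sigma$ loses at least twice the increase. Let $v$ be the first node of stage $i$ on $Q$. The length of $Q$ up to $v$ is $D-\sigma(v)$ plus the losses of its steps. Since $Q$ has length at most $D$,
\begin{equation}\label{eq:budget}
(\text{loss before }v)+(\text{length after }v)\ \le\ \sigma(v)\ \le\ HW^i\ <\ W^{i+1}/2\ \le\ W^j/2 .
\end{equation}
By \eqref{eq:jump} and \eqref{eq:budget}, the walk does not visit stage $j$ after $v$. They also show that no step before $v$ increases $\sigma$ and ends in a stage $j'\ge j$.

Thus, before $v$, every step into a stage $j'\ge j$ comes from a node with larger $\sigma$, which lies in a stage at least $j'$. So these visits to the stages $j'\ge j$ form an initial segment of $Q$, along which $\sigma$ decreases. In particular, the visits to stage $j$ are consecutive.

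A step from $(j,z)$ to $(j,z')$ is then a type II edge with $z\prec_1z'$. Its loss is $W^{j-a_t}$, where $t$ is the largest index with $z\prec_tz'$. By \eqref{eq:budget}, this loss is less than $W^{i+1}$, so $j-i\le a_t$ and $t\ge t(j-i)$. The relations are nested, so $z\prec_{t(j-i)}z'$. Transitivity completes the proof. \hfill$\square$

\bigskip
\noindent\emph{Proof of Theorem \ref{thm:lower}.}
Put $a_0=0$. Since $L\le H\le T^{8T}$, we have $n=HL\le T^{16T}$ and
\[
\log_2D=(2L+1)\log_2(4HL)\le3H\,(2+2\log_2H)\le6H^2\le6\,T^{16T}.
\]

\smallskip
\emph{The fractional optimum is less than $4L/T$.}
For each $t$, fix a partition $\mathcal K_t$ of $Z$ into $a_t$ many $t$-chains, as in (C1). For each $i\in[2L-1]$ we define a random route $P_i$. In each stage $j\in\{L+1,\dots,2L\}$ with $1\le j-i\le L$, it visits the clients of a uniformly random chain of $\mathcal K_{t(j-i)}$. It takes the stages in decreasing order, and the clients of each chain in increasing order of time.

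Consecutive nodes of $P_i$ are joined by an edge. A type I edge adds no regret. A type II edge in stage $j$ adds at most $W^{j-a_{t(j-i)}}\le W^i$. There are at most $HL$ steps, so $\reg(P_i)\le W^{i+1}$. The last client lies in a stage above $i$, so its value of $\sigma$ is at least $W^{i+1}$. By \eqref{eq:feasible}, the route is feasible.

Define $x_P=\frac2T\sum_i\Pr[P_i=P]$, which has value less than $4L/T$. Fix a client $(j,z)$. Every $i$ with $1\le j-i\le L$ lies in $[2L-1]$. For each $t$, exactly $a_t-a_{t-1}\ge a_t/2$ of these indices have $t(j-i)=t$. Each of the corresponding routes visits $(j,z)$ with probability $1/a_t$. So the coverage of $(j,z)$ is at least
\[
\sum_{t=1}^T\frac2T\cdot\frac{a_t}2\cdot\frac1{a_t}=1 .
\]

\smallskip
\emph{The integral optimum is more than $L/4$.}
Consider feasible routes that visit all clients. Replace each step by a shortest path in the graph, which gives walks of length at most $D$. For an integer $i$, let $n_i$ be the number of walks whose lowest stage is $i$. We claim that for every stage $j\le2L$ there is an index $t\in\{0,\dots,T\}$ with
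\begin{equation}\label{eq:dense}
\sum_{i=j-a_t}^{j}n_i>\frac{a_t+1}4 .
\end{equation}
Suppose that this fails for some $j$. The case $t=0$ gives $n_j=0$. Hence every walk that visits stage $j$ has a lowest stage $i<j$, and $j-i<L$. By Lemma~\ref{lem:walks}, such a walk covers a $t(j-i)$-chain in stage $j$. For each $t\ge1$, at most $(a_t+1)/4\le a_t/2$ walks have $t(j-i)=t$. By (C2), some client of stage $j$ is not visited. This contradiction proves the claim.

Start with $j=2L$, and select an interval $\{j-a_t,\dots,j\}$ that satisfies \eqref{eq:dense}. Repeat with $j-a_t-1$ in place of $j$, as long as this number exceeds $L$. The selected intervals are disjoint, and together they contain all $L$ stages of clients. Summing \eqref{eq:dense} over them gives $\sum_in_i>L/4$.

\smallskip
The two bounds give $\OPT>(T/16)\,\LP$. For the last statement, note that $J\le n$ and $\LP\le n$. Take the largest power of two $T$ with $6\,T^{16T}\le X$. Then $T=\Omega(\log X/\log\log X)$. \hfill$\square$

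\end{document}
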